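# Nonlinear stability of ion-acoustic solitary waves and their composites with rarefaction waves for the Euler–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small ion-acoustic solitary waves of the one-dimensional isothermal Euler–Poisson system are orbitally and asymptotically stable. This system is the Navier–Stokes–Poisson system without viscosity, and its solutions can develop shocks. The result holds for all entropy solutions whose data are close to the wave in the energy space. No smallness of derivatives, total variation or $L^\infty$ norm is required. It also holds when a weak rarefaction wave is superposed, and at any amplitude for which the solitary wave is linearly stable. The main step is a maximum principle showing that small relative energy forces one-sided bounds on the Riemann invariants after a short time.

## 1. Introduction

### 1.1. The Euler–Poisson system

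Isothermal ions in a plasma with Boltzmann electrons are described by
$$
n_t+(nu)_x=0,\qquad (nu)_t+(nu^2+Kn)_x=\nu u_{xx}-n\phi_x,\qquad -\phi_{xx}=n-e^\phi \tag{1.1}
$$
for $t>0$, $x\in\mathbb R$. Here $n>0$ is the density, $u$ the velocity, $\phi$ the potential and $K>0$ the temperature. The Debye length is scaled to one. For $\nu>0$ this is the Navier–Stokes–Poisson (NSP) system, whose composite waves of shock profile and rarefaction were shown to be stable by Shim [24]. Here we study the corresponding question for the Euler–Poisson system, so **$\nu=0$ throughout**. We write
$$
U=(n,m),\quad m=nu,\quad F(U)=(m,\,m^2/n+Kn),\quad a=\sqrt K,\quad V=\sqrt{1+K}.
$$
Smooth solutions can break down in finite time [1], so we work with weak ones.

**Definition 1.1.** An *entropy solution* with end states $U_\pm$ is a distributional solution of (1.1) with the following properties.

1. The functions $n,1/n,u,\phi$ are bounded on $[0,T]\times\mathbb R$ for each $T$.
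2. $U-U_\pm\in C([0,\infty);L^2(\mathbb R_\pm))$.
3. Every smooth convex entropy $\eta_*$ of $U_t+F(U)_x=0$, with flux $q_*$, satisfies $\partial_t\eta_*(U)+\partial_xq_*(U)\le-n\phi_x\,\partial_m\eta_*(U)$.

Cordier and Peng [7] proved that data of bounded variation, constant for large $\pm x$ and with $\inf n_0>0$, have a global weak solution satisfying the entropy condition. On each finite time interval its total variation is bounded and its density is bounded below. Such a solution has $L^1$-Lipschitz increments in time and its jumps are Lax shocks, so it satisfies Definition 1.1 (see [8]). Our estimates do not depend on the bounds in item 1.

### 1.2. Composite waves of solitary wave and rarefaction wave

Replacing the Poisson equation by $\phi=\ln n$ gives the quasi-neutral Euler system, whose sound speed is $V$. For $\delta_R\ge0$, take the end states
$$
(n_-,u_-)=(e^{\delta_R/V},-\delta_R),\qquad (n_+,u_+)=(1,0). \tag{1.2}
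$$
They are joined by the 1-rarefaction wave
$$
u^r=\max\{-\delta_R,\min\{x/t+V,0\}\},\qquad n^r=e^{-u^r/V}.
$$
At $t=0$, $(n^r,u^r)$ denotes the Riemann data.

Without viscosity, the place of the shock profile is taken by the *ion-acoustic solitary wave* of Sagdeev [23]. This is a traveling wave $(n_c,u_c,\phi_c)(x-ct)$ tending to $(1,0,0)$ at both ends, and it exists for $c$ in an interval $(V,c_K)$. The composite wave with its solitary wave located at $X$ is
$$
\mathcal W_{c,X}(t,x)=(n^r,n^ru^r,\ln n^r)(t,x)+(n_c-1,n_cu_c,\phi_c)(x-X).
$$

### 1.3. Literature review

For the NSP system, rarefaction waves were treated by Duan and Liu [10], and shock profiles by Duan, Liu and Zhang [11] and by Kang, Kwon and Shim [15]. Shim [24] combined the two waves using a weighted relative energy with a shift, following Kang, Vasseur and Wang [16]. Heat-conducting ions are considered in [5, 9, 18]. All these arguments rely on viscous dissipation.

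For $\nu=0$, solitary waves were studied in [3, 6]. Their linear stability at small amplitude is due to Haragus and Scheel [13] for $K=0$ and to Bae and Kwon [4] for $K>0$. The nonlinear problem has two obstacles. The energy–momentum functional is indefinite on infinite-dimensional subspaces, so the variational method does not apply. Also, perturbations may form shocks. Bae, Cuccagna and Maeda [2] obtain asymptotic stability under the assumption that the solution stays close to the wave for all time. To our knowledge, no unconditional result was known.

We borrow several ideas.

- The passage from weighted linear decay to nonlinear stability comes from Pego and Weinstein [22]. For lattices, where the variational method also fails, it is due to Friesecke and Pego [12] and Mizumachi [21].
- Monotonicity of the energy ahead of a solitary wave comes from Martel and Merle [19].
- Pairing a damping estimate with a linear estimate in a weaker norm follows Mascia and Zumbrun [20].
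- Exponential entropies go back to Lax [17]. We use the isothermal family of Huang and Wang [14].
- Tsuge [25] corrected Riemann invariants by a primitive of the energy to construct invariant regions for a difference scheme. Section 4.3 develops this idea into an $L^2$–$L^\infty$ estimate for arbitrary entropy solutions.

### 1.4. Main result

**Theorem 1.2.** *For each $K>0$ there is $\varepsilon_K>0$ such that, whenever $V<c_1<c_0<V+\varepsilon_K$, there are $\delta_0,C>0$ with the following property.*

*Let $(n,u,\phi)$ be an entropy solution with end states (1.2) and initial data $(n_0,u_0)$. Put $(n^\sharp,u^\sharp)=(n^r,u^r)|_{t=0}+(n_{c_0}-1,u_{c_0})$, and assume*
$$
\delta:=\|n_0-n^\sharp\|_{L^2}+\|\sqrt{n_0}\,(u_0-u^\sharp)\|_{L^2}+\sqrt{\delta_R}\le\delta_0 .
$$
*Then there are $X\in C^1([0,\infty))$ and a speed $c_\infty$ such that*
$$
\sup_{t\ge1}\big\|(n,nu,\phi)(t)-\mathcal W_{c_0,X(t)}(t)\big\|_{L^2(\mathbb R)}+|c_\infty-c_0|\le C\delta, \tag{1.3}
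$$
$$
\lim_{t\to\infty}\big\|(n,nu,\phi)(t)-\mathcal W_{c_\infty,X(t)}(t)\big\|_{L^2(c_1t,\infty)}=0,\qquad \lim_{t\to\infty}\dot X(t)=c_\infty. \tag{1.4}
$$
*The same holds for every $c_0\in(V,c_K)$ that satisfies the linear condition* (L) *of Section 2.2, and every $c_1\in(V,c_0)$.*

**Remark 1.3.** For $\delta_R=0$ this is the orbital and asymptotic stability of the solitary wave. For $0\le t\le1$, the relative energy defined in Section 3 is $O(\delta^2)$. By (1.3), the solution converges to the quasi-neutral Riemann solution in $L^2$ of the variable $x/t$, at rate $t^{-1/2}$.

**Remark 1.4.** Convergence in $L^2(\mathbb R)$ is not to be expected, since radiation and smaller solitary waves retain their energy. We do not verify (L) at large amplitude. We also do not treat end states whose Riemann solution contains a shock.

*Plan of the paper.* Section 2 describes the two waves. Section 3 defines the shift and states the a priori estimate. Section 4 proves the pointwise bounds, Section 5 the weighted estimates, and Section 6 the a priori estimate. The appendices deduce Theorem 1.2.

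## 2. Preliminaries

### 2.1. Smooth approximation of the rarefaction wave

For $0\le\delta_R\le1$, let $u^R$ solve
$$
u^R_t+(u^R-V)u^R_x=0,\qquad u^R(0,x)=-\frac{2\delta_R}{\pi}\int_{\sqrt{\delta_R}\,x}^\infty\frac{ds}{(1+s^2)^2}.
$$
Set $\phi^R=-u^R/V\ge0$ and $r=u^R_x\ge0$. Then $(e^{\phi^R},u^R)$ solves the quasi-neutral Euler system. All errors caused by this wave will be measured by
$$
k(t)=\delta_R^2(1+\delta_R^{3/2}t)^{-5/4}+\delta_R(1+\delta_R^{1/2}t)^{-3}.
$$
Note that $k\le2\delta_R$ and $\int_0^\infty k\,dt\le5\sqrt{\delta_R}$.

**Lemma 2.1.** *We have $|r_x|+|r_{xx}|\le Cr\le C\delta_R$ and*
$$
\|u^R-u^r\|_{L^2}+\|r\|_{L^2}\le C\sqrt{\delta_R},\qquad \|r^2+|r_x|\|_{L^\infty}+\big\||r_{xx}|+r|r_x|\big\|_{L^2\cap L^\infty}\le Ck .
$$
*For $x\ge0$, $|u^R|+r\le C\delta_R(1+\delta_R^{1/2}(x+t))^{-3}$. For $b>0$ and $s\ge t-1$,*
$$
\min\{1,e^{b(x-s)}\}\,(|u^R|+r)\le C_b\,k(t). \tag{2.1}
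$$

*Proof.* Let $x_0$ be the foot of the characteristic through $(t,x)$. Put $r_0=r(0,x_0)$, $\varsigma=(1+\delta_Rx_0^2)^{1/2}$, $\tau=\delta_R^{3/2}t$ and $J=\partial x/\partial x_0=1+tr_0$. Then
$$
J\asymp\frac{\varsigma^4+\tau}{\varsigma^4},\quad r=\frac{r_0}{J}\asymp\frac{\delta_R^{3/2}}{\varsigma^4+\tau},\quad |r_x|\le\frac{C\delta_R^{1/2}r}{\varsigma J^2},\quad |r_{xx}|+r|r_x|\le\frac{C\delta_R\,r}{\varsigma^2J^3}.
$$
These give the $L^\infty$ bounds. The squared $L^2$ norm of the last quantity is at most
$$
C\delta_R^5\int(\varsigma^4+\tau)^{-3}dx_0\le C\delta_R^{9/2}(1+\tau)^{-11/4}.
$$
The other $L^2$ bounds follow by interpolation, because $\|r\|_{L^1}=\delta_R$ and $L^1$ contraction gives $\|u^R-u^r\|_{L^1}\le C\sqrt{\delta_R}$. The bound for $x\ge0$ follows from $x_0\ge x+t$. It implies (2.1) for $x\ge0$. For $x<0$, use $e^{b(x-s)}\le e^{-b(t-1)}$. ∎

### 2.2. Solitary wave

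For $V<c<c_K$, the functions $n_c-1$, $u_c$, $\phi_c$ are smooth, even and positive [3, 6]. They satisfy
$$
n_cu_c=c(n_c-1),\qquad \big((c-u_c)^2-K\big)u_c'=(c-u_c)\phi_c',\qquad \inf(c-u_c)>a. \tag{2.2}
$$
The wave is a homoclinic orbit of a planar system, at a saddle with exponents $\pm\kappa_c$, where $\kappa_c^2=(c^2-V^2)/(c^2-K)$. It therefore depends smoothly on $c$. For any $\kappa<\kappa_{c_0}$ and $c$ near $c_0$, the three functions and their derivatives in $(c,y)$ are $O(e^{-\kappa|y|})$.

Put $U_c=(n_c,n_cu_c)$ and $\mathcal G=(-\partial_y^2+e^{\phi_{c_0}})^{-1}$. The linearized operator at speed $c_0$ is
$$
\mathcal LY=\partial_y\big((c_0-F'(U_{c_0}))Y\big)-\big(0,\ n_{c_0}\partial_y\mathcal GY_1+\phi_{c_0}'Y_1\big).
$$
Let $H^s_\beta$ have the norm $\|Y\|_{s,\beta}=\|e^{\beta y}Y\|_{H^s}$, and let $\langle\cdot,\cdot\rangle$ be the unweighted pairing. For $|\beta|<1$ and integers $s\ge-1$, Lax–Milgram and elliptic regularity show that $\mathcal G:H^s_\beta\to H^{s+2}_\beta$ is bounded.

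**Condition (L).** *There is $\beta>0$ with $4\beta^2<1-V/c_0$ such that $\mathcal L$, with domain $H^1_\beta$, generates a $C_0$ semigroup on $L^2_\beta$. There is a bounded projection $P$ onto $\operatorname{span}\{\partial_yU_c,\partial_cU_c\}|_{c=c_0}$ that commutes with the semigroup, and $\|e^{t\mathcal L}(I-P)\|\le Ce^{-bt}$ for some $b>0$.*

**Theorem 2.2** (Bae–Kwon [4]). *Fix $\beta_0\in(0,\sqrt{2V/3})$. If $\varepsilon=c_0-V>0$ is small enough and $\beta=\beta_0\sqrt\varepsilon$, then $\mathcal L$ generates a $C_0$ semigroup on $L^2_\beta$. Zero is an isolated eigenvalue, with generalized eigenspace spanned by $\partial_yU_c$ and $\partial_cU_c$ at $c=c_0$. The semigroup decays exponentially on the kernel of the corresponding spectral projection.*

The variables in [4] are $(n,u)$. Passing to $(n,m)$ conjugates the operator by a smooth, boundedly invertible matrix. Taking $\beta_0=1/(4\sqrt V)$ gives (L) for $V<c_0<V+\varepsilon_K$.

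From now on we assume only (L). Since $\kappa_{c_0}^2>1-V/c_0$, we can fix $\gamma$ and $\kappa$ with
$$
\beta<\gamma,\qquad 4\gamma^2<1-V/c_0,\qquad 2\gamma<\kappa<\kappa_{c_0}. \tag{2.3}
$$

Let $Z_c=(cu_c-u_c^2,\,u_c)$. For $W=(\rho,j)$, (2.2) gives $Z_c'\cdot(c-F'(U_c))W=(c-u_c)\phi_c'\rho$. We also have $n_c'=-\phi_c'''+e^{\phi_c}\phi_c'$. Integration by parts then gives, for any $\psi$,
$$
\big\langle Z_c,\ \partial_y((c-F'(U_c))W)-(0,n_c\psi_y+\phi_c'\rho)\big\rangle=c\int\phi_c'\big(-\psi_{yy}+e^{\phi_c}\psi-\rho\big)\,dy. \tag{2.4}
$$

**Lemma 2.3.** *At $c=c_0$ the following hold.*

(i) *$PY=\langle Y,\zeta_1\rangle\partial_yU_c+\langle Y,\zeta_2\rangle\partial_cU_c$, with $\zeta_i\in H^s_{-\beta}$ for every $s$.*

(ii) *Suppose $Y\in C([1,T];L^2_\beta)\cap C^1([1,T];H^{-1}_\beta)$, $PY=0$ and $Y_t=\mathcal LY+G$. Then $\langle G,\zeta_i\rangle=0$ and*
$$
\int_1^T\|Y\|_{-2,\beta}^2\,dt\le C\|Y(1)\|_{-2,\beta}^2+C\int_1^T\|G\|_{-2,\beta}^2\,dt .
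$$

(iii) *$\langle Z_c,\partial_cU_c\rangle\ne0$.*

*Proof.* By (2.2), the leading matrix $c_0-F'(U_{c_0})$ is boundedly invertible. Hence the domain of $(\mathcal L^*)^s$ is $H^s_{-\beta}$, with equivalent norms. The range of $P^*$ is finite-dimensional and invariant, so it lies in all these domains. This proves (i) and the first claim of (ii).

The adjoint semigroup commutes with $\mathcal L^*$, so $e^{t\mathcal L^*}(I-P^*)$ decays exponentially on $H^2_{-\beta}$. Pairing $Y(s)$ with $e^{(t-s)\mathcal L^*}(I-P^*)\zeta$, for $\zeta\in H^2_{-\beta}$, gives
$$
\|Y(t)\|_{-2,\beta}\le Ce^{-b(t-1)}\|Y(1)\|_{-2,\beta}+C\int_1^te^{-b(t-s)}\|G(s)\|_{-2,\beta}\,ds .
$$
Young's inequality completes (ii).

By (2.4), $\mathcal L^*Z_{c_0}=0$. Thus $\langle Z_{c_0},e^{t\mathcal L}Y\rangle$ is constant, and $Z_{c_0}$ annihilates $\ker P$. It annihilates $\partial_yU_{c_0}$ by parity. Since $Z_{c_0}\neq0$, (iii) follows. ∎

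### 2.3. Construction of the approximate composite wave

Given $C^1$ functions $c(t)$ and $X(t)$, put
$$
y=x-X(t),\qquad \sigma=\dot X-c,\qquad \mu=|\sigma|+|\dot c|,
$$
$$
\bar u=u^R+u_c(y),\qquad \bar\phi=\phi^R+\phi_c(y)\ge0,\qquad \bar n=e^{\bar\phi}-\bar\phi_{xx},\qquad \bar U=(\bar n,\bar n\bar u).
$$
The Poisson equation holds exactly, and $\bar n=n_c+O(\delta_R)$. Define the residuals
$$
f_1=\bar n_t+(\bar n\bar u)_x,\qquad f_2=\bar u_t+\bar u\bar u_x+K(\ln\bar n)_x+\bar\phi_x,\qquad \bar d=\bar\phi_t+\bar u\bar\phi_x+\bar u_x .
$$
For the rarefaction alone, $\bar d=0$ and $f=(f_1,f_2)=O(|r_{xx}|+r|r_x|)$. For the solitary wave alone, $f$ contains only the terms in $\dot c$ and $\sigma$. Hence $|\bar d|\le C(1+\mu)e^{-\kappa|y|}$ and
$$
\begin{gathered}
f=(\dot c\,\partial_c-\sigma\partial_y)(n_c,u_c)+f^0,\\
|f^0|\le C(|r_{xx}|+r|r_x|)+C(1+\mu)e^{-\kappa|y|}(|u^R|+r).
\end{gathered} \tag{2.5}
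$$

## 3. A priori estimate and proof of Theorem 1.2

### 3.1. The relative energy

Write
$$
\rho=n-\bar n,\quad w=u-\bar u,\quad \psi=\phi-\bar\phi,\quad \ell=\ln(n/\bar n),\quad p=nw,\quad \rho_e=e^\phi-e^{\bar\phi}.
$$
Then $\psi_{xx}=\rho_e-\rho$ and $W:=U-\bar U=(\rho,\,p+\bar u\rho)$. With $H(n|\bar n)=n\ln(n/\bar n)-n+\bar n$, define
$$
\eta=\tfrac12nw^2+KH(n|\bar n),\qquad E=\eta+\tfrac12\psi_x^2+H(e^\phi|e^{\bar\phi}),\qquad \mathcal E(t)=\int E\,dx .
$$
In the variables $(t,y)$, the perturbation solves
$$
W_t=\partial_y\big(\dot XW-F'(\bar U)W-(0,nw^2)\big)-(0,n\psi_y+\rho\bar\phi_y)+\sigma\partial_yU_c-\dot c\,\partial_cU_c+f^1, \tag{3.1}
$$
where $f^1$ obeys the same bound as $f^0$.

The Poisson equation has a unique bounded solution, and its linearization is invertible from $H^1$ to $H^{-1}$. Definition 1.1, (3.1) and the implicit function theorem therefore give
$$
W,p\in C(L^2)\cap C^1(H^{-1}),\qquad \psi\in C(H^2)\cap C^1(H^1).
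$$
This regularity justifies the product rules below. Differential inequalities are meant in the sense of distributions.

### 3.2. Construction of the shift

Fix a smooth $\chi_0:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For a large $R$, put $\chi(y)=\chi_0(y-R)$. We determine $c(t)$ and $X(t)$ by
$$
\langle\chi W,\zeta_1\rangle=\langle\chi W,\zeta_2\rangle=0. \tag{3.2}
$$
For $R$ large and $c$ near $c_0$,
$$
\text{the matrix }\big(\langle\chi\partial_yU_c,\zeta_i\rangle,\ \langle\chi\partial_cU_c,\zeta_i\rangle\big)_{i=1,2}\text{ is within }\tfrac14\text{ of the identity.} \tag{3.3}
$$
Appendix A uses this to solve (3.2).

### 3.3. A priori estimate

Define the local energies
$$
A(t)=\int\operatorname{sech}^2(\gamma(y-R))\,E\,dy,\qquad B(t)=\int e^{2\beta y}\chi^2\eta\,dy .
$$

**Proposition 3.1.** *There are $R,\delta_1,C_*>0$ with the following property. Suppose that $c,X\in C^1([0,T])$ satisfy (3.2), that $|X(0)|\le1$, and that*
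$$
\sqrt{\mathcal E(t)}+|c(t)-c_0|+\sqrt{\delta_R}\le\delta_1\qquad(0\le t\le T). \tag{3.4}
$$
*Let $d_0$ be the left side of (3.4) at $t=0$. Then*
$$
\sup_{[0,T]}\big(\mathcal E+|c-c_0|^2\big)+\int_0^T(A+\mu^2)\,dt\le C_*d_0^2 .
$$

These hypotheses are in force until the end of Section 6. Positive constants $C$ and $b$ are independent of $R$, while $C_R$ may depend on it. None depends on $T$ or on the solution. The number $\delta_1$ is chosen after $R$.

**Lemma 3.2.** *We have $|W|+|p|\le C(\sqrt\eta+\eta)$, $X(t)\ge t-1$, and*
$$
\|\psi\|_{H^1\cap W^{1,\infty}}\le C\sqrt{\mathcal E},\qquad \mu\le C_R(\sqrt{\mathcal E}+k),\qquad \|(f^0,f^1)\|_{L^2\cap L^\infty}\le Ck .
$$

*Proof.* The first bound follows from $H(n|\bar n)\ge\rho^2/(2\max\{n,\bar n\})$ and $p^2\le2n\eta$.

By Cauchy–Schwarz, $\big|\int_0^{\psi(x)}H(e^s|1)^{1/2}ds\big|\le C\mathcal E$. This bounds $\psi$ in $L^\infty$, and hence in $H^1$. Integrating $\psi_{xx}=\rho_e-\rho$ over unit intervals bounds $\psi_x$ in $L^\infty$.

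Pair (3.1) with $\chi\zeta_i$, which lies in $L^2\cap L^\infty$ together with its derivative. By (3.2) and (3.3),
$$
\mu\le C_R(1+\mu)\sqrt{\mathcal E}+C_R\|f^1\|_{L^2}.
$$
Since $\|f^1\|_{L^2}\le C(1+\mu)\delta_R$, we obtain $\mu\le C_R\delta_1$. Thus $\mu\le1$ and $\dot X\ge1$ for small $\delta_1$, so $X(t)\ge t-1$. Now (2.1) and (2.5) give the remaining bounds. ∎

### 3.4. Main ideas for the proof

Theorem 1.2 follows from Proposition 3.1 by the arguments in the appendices. The proposition expresses that the solitary wave outruns its perturbation. The danger is a perturbation of small energy and large amplitude, whose energy might move as fast as the wave. We show that a characteristic carrying a large Riemann invariant overtakes relative energy at a definite rate. Since little energy is available, such a characteristic cannot survive for long.

Once this is known, weighted energy estimates control the region ahead of the wave and the high frequencies near it. The linear theory is needed only in $H^{-2}_\beta$. In that norm the nonlinearity is quadratic in the energy norm, even across shocks.

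## 4. Relative energy and pointwise bounds

### 4.1. Identities for the relative energy

In the variables $(t,x)$, let $Dq=q_t+(\bar uq)_x$ and
$$
g=p\big(\tfrac12w^2+K\ell\big)=w\eta+K\rho w .
$$
The equations give $D\rho+p_x=-f_1$ and
$$
Dp+(nw^2+K\rho)_x=-\bar u_xp+K\rho(\ln\bar n)_x-n\psi_x-nf_2, \tag{4.1}
$$
$$
D\eta+g_x\le-\bar u_xnw^2-p\psi_x-pf_2-K\rho f_1/\bar n. \tag{4.2}
$$
For smooth solutions, (4.2) is an equality, obtained from
$$
DH(n|\bar n)+(p\ell)_x=p\ell_x-\rho f_1/\bar n,
$$
$$
(\tfrac12nw^2)_t+(\tfrac12unw^2)_x=-p(K\ell_x+\psi_x+f_2)-\bar u_xnw^2 .
$$
For entropy solutions, the inequality holds because $\eta$ differs from the convex entropy $m^2/(2n)+Kn\ln n$ by an affine function of $U$ with $C^1$ coefficients.

For the electric part, set
$$
\dot\psi=\psi_t+\bar u\psi_x,\qquad z=p-\psi_{xt}-\bar u\psi_{xx},\qquad h=\bar d\rho_e+f_1 .
$$
Since $z_x=p_x-D\psi_{xx}=-D\rho_e-f_1$, we have
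$$
z+\dot\psi_x=p+\bar u_x\psi_x,\qquad z_x+e^\phi\dot\psi=-h. \tag{4.3}
$$
It follows that
$$
D\big(\tfrac12\psi_x^2+H(e^\phi|e^{\bar\phi})\big)+(\psi z)_x=p\psi_x+\tfrac12\bar u_x\psi_x^2+\bar d\,H(e^\phi|e^{\bar\phi})-\psi h .
$$
Adding (4.2) gives
$$
\begin{gathered}
DE+(g+\psi z)_x\le-r\big(nw^2-\tfrac12\psi_x^2\big)+S,\\
|S|\le Ce^{-\kappa|y|}E+C|f|(|\rho|+|p|+|\psi|).
\end{gathered} \tag{4.4}
$$
By Lemma 3.2, $\mathcal E'\le C_R(\mathcal E+k^2)$. Gronwall's inequality yields
$$
\sqrt{\mathcal E}+\mu+|c-c_0|\le C_Rd_0\qquad(0\le t\le\min\{1,T\}). \tag{4.5}
$$
We may therefore assume $T>1$.

### 4.2. Two algebraic inequalities

**Lemma 4.1.** (i) *For each $\theta>0$ there is $b_\theta>0$ such that $w+a\ell\ge\theta$ implies*
$$
(w+a)\eta-g\ge b_\theta\,\bar n\,(1+|w|).
$$

(ii) *For each $\epsilon\in(0,1)$ there is $\theta>0$ such that $|w|+a\ell\le\theta$ implies*
$$
n\le(1+\epsilon)\bar n,\qquad |g|\le(1+\epsilon)\Big(\frac{Knw^2}{2s}+sKH(n|\bar n)\Big)\quad\text{for }s\in\{a,V\}. \tag{4.6}
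$$

*Proof.* By scaling, take $\bar n=a=1$, so that $s\ge1$. Write $H=H(n|1)$.

(i) The left side equals $\frac12nw^2+H-(n-1)w$. If $n\le1$, then $w\ge\theta$, and this quantity is at least $w\min\{\theta/2,1\}$. If $n\ge1$, write it as
$$
\frac n2\Big(w-\frac{n-1}{n}\Big)^2+\Big(H-\frac{(n-1)^2}{2n}\Big).
$$
The second bracket is positive for $n>1$ and tends to infinity with $n$. So the sum is positive on the closed set $\{n\ge1,\ w+\ell\ge\theta\}$, and its ratio to $1+|w|$ tends to infinity at infinity in that set. This proves (i).

(ii) The bound on $n$ is immediate. Consider the ratio $|g|/(nw^2/(2s)+sH)$. It is continuous away from $(\ell,w)=(0,0)$, and its upper limit at that point is at most $1$. It tends to zero as $\ell\to-\infty$ with $|w|+\ell\le1$. By compactness, it suffices to bound it by $1$ when $|w|\le\lambda:=-\ell$.

In that region $H/n=e^\lambda-1-\lambda$. If $w^2/2\le\lambda$, then
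$$
|g|/n\le|w|\lambda\le w^2/(2s)+s\lambda^2/2 .
$$
Otherwise
$$
|g|/n\le\lambda^3/2-\lambda^2\le\lambda^2/2+\lambda^3/6+\lambda^4/24\le H/n . \qquad∎
$$

### 4.3. A maximum principle

**Proposition 4.2.** *Given $\theta>0$, if $\delta_1$ is small enough, then for every $t\in[1,T]$,*
$$
|w|+a\ell\le\theta\qquad\text{for a.e. }x .
$$

*Proof.* Fix $t_0\in[0,T-1]$. On $[t_0,t_0+1]$, let $\Psi(t,x)=\int_x^\infty\eta\,dx'$. This function is continuous, and $0\le\Psi\le\delta_1^2$. By (4.2) and Lemma 3.2,
$$
\Psi_x=-\eta,\qquad \Psi_t\le\bar u\eta+g+C\delta_1. \tag{4.7}
$$

For $\alpha>1$, put $\xi=\sqrt{1-1/\alpha}$ and $\eta_\alpha=n^\alpha e^{\alpha\xi u/a}$. A direct calculation shows that $\eta_\alpha$ is an entropy with flux $(u+a\xi)\eta_\alpha$. It is convex, since it equals $nG(1/n,m/n)$ for the convex function $G(v,u)=v^{1-\alpha}e^{\alpha\xi u/a}$. Hence
$$
\partial_t\eta_\alpha+\partial_x\big((u+a\xi)\eta_\alpha\big)\le-\frac{\alpha\xi}{a}\phi_x\eta_\alpha. \tag{4.8}
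$$

Introduce the barrier
$$
\Gamma(t,\Psi)=\frac\theta2+\Lambda(\delta_1^2-\Psi)+M\big(2\delta_1^2(t_0+1-t)-\Psi\big)_+^2 ,
$$
where $\Lambda>0$ is chosen below. Take $M\ge0$, depending on the solution, so large that $\Gamma\ge|w|+a\ell$ at $t=t_0$. The partial derivatives of $\Gamma$ satisfy
$$
\Gamma_\Psi\le-\Lambda,\qquad -\Gamma_t=2\delta_1^2(|\Gamma_\Psi|-\Lambda).
$$
Let
$$
\Theta_\alpha=\exp\Big(\frac\alpha a\big(a\ell+\xi w-\Gamma(t,\Psi)\big)\Big)\operatorname{sech}x .
$$

Test (4.8) with the positive function $\Theta_\alpha/\eta_\alpha$, which depends only on $t,x,\bar n,\bar u,\Psi$. To justify this, first mollify $\Psi$ in $(t,x)$ on an interior time interval. The test function increases with $\Psi$, so the mollified inequality (4.7) can be inserted. Then remove the mollification by bounded convergence, and reach the endpoints by continuity in time. The result is
$$
\frac d{dt}\int\Theta_\alpha\,dx\le\int\Theta_\alpha\Big(\frac\alpha a\,\Xi+|u|+a\Big)dx,
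$$
$$
\Xi=C_1(1+|w|)-\Gamma_t-|\Gamma_\Psi|\big((w+a\xi)\eta-g-C\delta_1\big).
$$
Here $C_1$ depends only on the uniform bounds for $\phi_x$, $\bar u$, and the first derivatives of $\bar u$ and $\ln\bar n$.

Consider the set where $w+a\ell\ge\theta/4$. For small $\delta_1$ and all sufficiently large $\alpha$, Lemma 4.1(i) bounds the last bracket in $\Xi$ below by $b(1+|w|)$, with $b=b(\theta)>0$. Take $\Lambda=C_1/b$ and $2\delta_1^2\le b$. Then $\Xi\le0$ on this set.

Outside this set, $\Theta_\alpha\le e^{-\alpha\theta/(8a)}\operatorname{sech}x$ for large $\alpha$, and $\Xi$ is bounded independently of $\alpha$.

Since $\Theta_\alpha(t_0)\le\operatorname{sech}x$, Gronwall's inequality shows that $\int\Theta_\alpha(t_0+1)\,dx$ stays bounded as $\alpha\to\infty$. Therefore, at time $t_0+1$,
$$
w+a\ell\le\Gamma\le\theta/2+\Lambda\delta_1^2\le\theta\quad\text{a.e.}
$$
for small $\delta_1$. The conditions imposed on $\delta_1$ involve neither $M$ nor the sup norm of the solution. The reflection $(x,u,\bar u)\mapsto(-x,-u,-\bar u)$ preserves everything used here and gives the bound for $-w+a\ell$. ∎

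Consequently (4.6) holds on $[1,T]$, with any prescribed $\epsilon$ once $\delta_1$ is small. In particular, on $[1,T]$,
$$
|W|^2+p^2\le C\eta,\qquad |g|\le(1+\epsilon)a\eta,\qquad |S|\le Ce^{-\kappa|y|}(E+\mu^2)+C|f^0|\sqrt E. \tag{4.9}
$$

## 5. Weighted estimates

Throughout this section $t\in[1,T]$, and $\|\cdot\|$ is the $L^2$ norm.

### 5.1. Energy ahead of a supersonic curve

**Lemma 5.1.** *Fix $\gamma'\in(0,\frac12)$ and $v_0$ with $v_0(1-3\gamma'^2)>V$, and let $\delta_1$ be small. For a $C^1$ curve $s(t)\ge t-1$ with $\dot s\ge v_0$, put*
$$
\omega=\frac{1+\tanh(\gamma'(x-s))}{\gamma'},\qquad \vartheta=\operatorname{sech}(\gamma'(x-s)).
$$
*Then, with constants independent of the curve,*
$$
\frac d{dt}\int\omega E+b\int\vartheta^2E\le C\int\omega e^{-\kappa|y|}(E+\mu^2)+Ck(\sqrt{\mathcal E}+k). \tag{5.1}
$$

*Proof.* By (4.3),
$$
z-\big(e^{-\phi}(z_x+h)\big)_x=p+\bar u_x\psi_x .
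$$
Multiply by $\vartheta^2z$ and integrate. We have $e^{-\phi}\le3/2$ and $|\vartheta_x|\le\gamma'\vartheta$, and therefore
$$
(z_x+h)\big(z_x+2z\vartheta_x/\vartheta\big)\ge-\tfrac12h^2-2\gamma'^2z^2 .
$$
This gives
$$
\|\vartheta z\|\le(1-3\gamma'^2)^{-1}\|\vartheta(p+\bar u_x\psi_x)\|+2\|\vartheta h\|. \tag{5.2}
$$
The same calculation without the weight gives
$$
\|z\|+\|\dot\psi\|\le C(\sqrt{\mathcal E}+\mu+k). \tag{5.3}
$$

Next use $\|\vartheta\psi\|\|\vartheta p\|\le\int\vartheta^2\big(\frac{p^2}{2V}+\frac{V\psi^2}2\big)$. By (4.6), the identity $K+1=V^2$, and the bounds $\bar n\le1+C\delta_1+Ce^{-\kappa|y|}$ and $\bar\phi\ge0$,
$$
|g|+\frac{p^2}{2V}+\frac{V\psi^2}2\le(1+C\epsilon+C\delta_1)VE+Ce^{-\kappa|y|}E .
$$
We also have $\bar u\le Ce^{-\kappa|y|}$ and
$$
\|\vartheta h\|^2+\|\vartheta\bar u_x\psi_x\|^2\le C\delta_1\int\vartheta^2E+C\int\vartheta^2e^{-\kappa|y|}(E+\mu^2)+Ck^2 .
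$$
Fix $\epsilon$ small and then take $\delta_1$ small. By (5.2) and Young's inequality,
$$
\int\vartheta^2(\bar uE+g+\psi z)\le(v_0-b)\int\vartheta^2E+C\int\vartheta^2e^{-\kappa|y|}(E+\mu^2)+Ck^2 .
$$
Now test (4.4) with $\omega$. Since $\omega_x=\vartheta^2\le\omega$, and $\omega r\le Ck$ by (2.1), the result follows from (4.9). ∎

By (2.3), the lemma applies with $\gamma'=\gamma$ and $s=X+R$. For this choice,
$$
\omega\le Ce^{2\gamma(y-R)},\qquad \omega e^{-\kappa|y|}\le Ce^{-(\kappa-2\gamma)|y|}\vartheta^2 .
$$
Hence there is $R_0$, independent of $R$, such that the term containing $E$ on the right of (5.1) can be absorbed on $|y|>R_0$. We obtain
$$
\frac d{dt}\int\omega E+bA\le Ce^{-2\gamma R}\Big(\int_{|y|\le R_0}E+\mu^2\Big)+Ck(\sqrt{\mathcal E}+k). \tag{5.4}
$$

### 5.2. Energy near the solitary wave

**Lemma 5.2.** *For large $R\ge R_0$ and small $\delta_1$,*
$$
\int_1^T\Big(\int_{|y|\le R_0}E\,dy+\mu^2\Big)dt\le Ce^{2\beta R}\int_1^TA\,dt+C_Rd_0^2 .
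$$

*Proof.* Put $Y=\chi W$, so that $\|Y\|_{0,\beta}^2\le CB$ by (4.9). Terms containing derivatives of $\chi$ are supported in $[R,R+1]$, where $\int_R^{R+1}E\le CA$.

*Step 1: the potential.* We have $\chi\psi=\mathcal G(Y_1+q)$, with
$$
q=-2\chi'\psi_y-\chi''\psi+\chi(e^{\phi_{c_0}}\psi-\rho_e).
$$
The last term is bounded by $C\delta_1|\chi\psi|$ and can be absorbed. Thus
$$
\|\chi\psi\|_{1,\beta}\le C\|Y\|_{-1,\beta}+Ce^{\beta R}\sqrt A,\qquad \|q\|_{0,\beta}\le Ce^{\beta R}\sqrt A+C\delta_1\sqrt B. \tag{5.5}
$$

*Step 2: the weak norm.* Multiplying (3.1) by $\chi$ gives
$$
Y_t=\mathcal LY+\chi(\sigma\partial_yU_c-\dot c\,\partial_cU_c)+\mathcal R,
$$
where
$$
\begin{aligned}
\mathcal R={}&\partial_y\Big[\big(\dot X-c_0-F'(\bar U)+F'(U_{c_0})\big)Y-(0,\chi nw^2)\Big]-\chi'\big(\dot XW-F(U)+F(\bar U)\big)\\
&-\Big(0,\ n_{c_0}(\partial_y\mathcal Gq-\chi'\psi)+\chi(\rho+\bar n-n_{c_0})\psi_y+\chi\rho(\bar\phi-\phi_{c_0})_y\Big)+\chi f^1 .
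\end{aligned}
$$
Since $L^1\subset H^{-1}$,
$$
\|\partial_y(\chi nw^2)\|_{-2,\beta}\le C\int e^{\beta y}\chi\eta\le C\sqrt{\mathcal EB}.
$$
The quantities $\dot X-c_0$, $\bar U-U_{c_0}$, $(\bar\phi-\phi_{c_0})_y$ and $\psi_y$ are bounded by $C_R\delta_1$. Together with (5.5), this controls the other terms of $\mathcal R$.

By (3.2), $PY=0$. Lemma 2.3(ii) and (3.3) then give $\mu\le C\|\mathcal R\|_{-2,\beta}$. Hence
$$
\mu+\|\mathcal R\|_{-2,\beta}\le Ce^{\beta R}\sqrt A+C_R(\delta_1\sqrt B+k). \tag{5.6}
$$
The integral estimate of Lemma 2.3(ii) and (4.5) now yield
$$
\int_1^T\big(\|Y\|_{-2,\beta}^2+\mu^2\big)\le Ce^{2\beta R}\int_1^TA+C_R\delta_1^2\int_1^TB+C_Rd_0^2. \tag{5.7}
$$

*Step 3: the energy norm.* By (2.2) and (4.9), $(\dot X-\bar u)\eta-g\ge b\eta$. Also $-\bar u_x\le Ce^{-\kappa|y|}$, because $r\ge0$. Test (4.2) with $\varpi\chi^2$, where
$$
\varpi(y)=\exp\Big(2\beta y+M_0\int_{-\infty}^y\operatorname{sech}(\kappa s)\,ds\Big)\asymp e^{2\beta y}.
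$$
For a fixed large $M_0$, the flux term absorbs $-\bar u_xnw^2$. Young's inequality and (5.5) give
$$
\frac d{dt}\int\varpi\chi^2\eta+bB\le C\big(\|Y\|_{-1,\beta}^2+\mu^2+e^{2\beta R}A\big)+C_Rk^2 .
$$
By interpolation, $\|Y\|_{-1,\beta}^2\le C\sqrt B\,\|Y\|_{-2,\beta}$. Integrate in time, insert (5.7), and take $C_R\delta_1^2$ small. This gives
$$
\int_1^TB\le Ce^{2\beta R}\int_1^TA+C_Rd_0^2 .
$$
Finally, $\int_{|y|\le R_0}E\le C(B+\|\chi\psi\|_{1,\beta}^2)$, so (5.5) and (5.7) complete the proof. ∎

### 5.3. Estimate in the rarefaction wave

The term $\frac12r\psi_x^2$ in (4.4) has the wrong sign, and $\|r\|_{L^\infty}$ is not integrable in time. We compensate for it with the functional $\mathcal J=\int rp\psi_x\,dx$.

**Lemma 5.3.** *We have $|\mathcal J|\le C\delta_R\mathcal E$ and*
$$
\mathcal J'\le\int r(nw^2-\psi_x^2)+C\delta_1\int r(nw^2+\psi_x^2)+C_Rk(\sqrt{\mathcal E}+k).
$$

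*Proof.* The first bound follows from (4.9). Lemma 2.1 and the identity $r_t+\bar ur_x=(V+u_c)r_x-r^2$ give
$$
|r_t+\bar ur_x|+|r_x|+r\big(|\bar u_x|+|\bar n_x|+|\bar\phi_x|+e^{-\kappa|y|}\big)\le Ck,\qquad \|rf\|+\|rh\|\le Ck .
$$
Write $\simeq$ for equality up to an error bounded by $C_Rk(\sqrt{\mathcal E}+k)$. By (4.1) and $\psi_{xt}+\bar u\psi_{xx}=p-z$,
$$
\mathcal J'\simeq\int r\big[nw^2(n+\psi_{xx})-n\psi_x^2+K\rho\psi_{xx}-pz\big].
$$
We have $n+\psi_{xx}=\bar n+\rho_e$ and $\int r\psi_{xx}\psi_x^2=-\frac13\int r_x\psi_x^3\simeq0$. So the first two terms contribute $\int r(\bar n+\rho_e)(nw^2-\psi_x^2)$, up to admissible errors.

The other two terms have a favorable sign. Integration by parts, (4.3) and (5.3) give
$$
\int r\rho\psi_{xx}\simeq-\int r(\psi_{xx}^2+e^\phi\psi_x^2),\qquad \int rpz\simeq\int r(z^2+e^\phi\dot\psi^2).
$$
It remains to use $|\bar n+\rho_e-1|\le C\delta_1+Ce^{-\kappa|y|}$. ∎

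## 6. Proof of the a priori estimate

Let $N=\sup_{[0,T]}\sqrt{\mathcal E}$. Integrating (5.4) and using Lemma 5.2 and (4.5), we find
$$
\int_1^TA\le Ce^{-2(\gamma-\beta)R}\int_1^TA+C_Rd_0(d_0+N).
$$
Since $\gamma>\beta$ and $C$ is independent of $R$, we can fix $R$ so that the first term is absorbed. From now on constants may depend on $R$. Lemma 5.2 and (4.5) give
$$
\int_0^T(A+\mu^2)\,dt\le Cd_0(d_0+N). \tag{6.1}
$$

Because $\kappa>2\gamma$, we have $\int e^{-\kappa|y|}E\le CA$. Add $\frac34$ times the inequality of Lemma 5.3 to the integral of (4.4). The terms containing $r$ have a nonpositive sum, so
$$
\big(\mathcal E+\tfrac34\mathcal J\big)'\le C(A+\mu^2)+Ck(N+k)\qquad\text{on }[1,T].
$$
By (6.1) and (4.5), $N^2\le Cd_0(d_0+N)$. Hence $N\le Cd_0$.

It remains to control the speed. Put
$$
\mathcal H(c)=\int_{c_0}^c\langle Z_s,\partial_sU_s\rangle\,ds,\qquad Q(t)=\mathcal H(c(t))+\langle Z_{c(t)},W(t)\rangle .
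$$
Differentiate using (3.1). The two terms $\pm\dot c\langle Z_c,\partial_cU_c\rangle$ cancel, and $\langle Z_c,\partial_yU_c\rangle=0$. By (2.1), replacing $(\bar U,\bar\phi)$ by $(U_c,\phi_c)$ costs $O(k)$. Thus (2.4) gives
$$
Q'=\dot c\langle\partial_cZ_c,W\rangle-\sigma\langle Z_c',W\rangle+\int\big[c\phi_c'(e^{\phi_c}\psi-\rho_e)+u_c'nw^2-u_c\rho\psi_y\big]dy+O(k).
$$
Since $|e^{\phi_c}\psi-\rho_e|\le C(\psi^2+|u^R||\psi|)$, it follows that
$$
|Q'|\le C(A+\mu^2+k)\qquad\text{on }[1,T]. \tag{6.2}
$$
Together with (4.5) and $N\le Cd_0$, this gives $|\mathcal H(c(t))|\le Cd_0$. By Lemma 2.3(iii), $\mathcal H'(c_0)\ne0$, so $|c(t)-c_0|\le Cd_0$. Proposition 3.1 is proved. ∎

## Appendix A. Global-in-time bound

Regard the two left sides of (3.2) as functions of $(t,X,c)$. They are $C^1$. By (3.3), their Jacobian in $(X,c)$ is within $\frac12$ of $\operatorname{diag}(1,-1)$ whenever $|c-c_0|$, $\delta_R$ and $\|W\|_{L^1+L^2}$ are small.

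At $(t,X,c)=(0,0,c_0)$, the hypothesis of Theorem 1.2 and Lemma 2.1 give
$$
\|\rho\|_{L^2}+\|\sqrt n\,w\|_{L^2}\le C\delta .
$$
The inverse function theorem provides a solution of (3.2) at $t=0$ with $|X(0)|+|c(0)-c_0|\le C\delta$. The displayed bound persists for these parameters. The implicit function theorem for the Poisson equation gives $\|\psi(0)\|_{H^2}\le C\delta$. Since $H(n|\bar n)\le\rho^2/\bar n$, we conclude that $d_0\le C\delta$.

The implicit function theorem continues $(X,c)$ as $C^1$ functions while (3.4) holds, and Lemma 3.2 bounds their derivatives. For small $\delta_0$, Proposition 3.1 improves the right side of (3.4) to $\delta_1/2$. Hence $(X,c)$ exist for all time, and
$$
\sup_{t\ge0}\big(\mathcal E+|c-c_0|^2\big)+\int_0^\infty(A+\mu^2)\,dt\le C\delta^2. \tag{A.1}
$$
By Lemma 2.1, $\|(\bar U,\bar\phi)-\mathcal W_{c_0,X(t)}\|_{L^2}\le C\delta$. With (4.9) and Lemma 3.2, this proves the bound on the supremum in (1.3).

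## Appendix B. Time-asymptotic behavior

By (A.1), the function $\mathcal K=A+\mu^2+k$ is integrable in time. For every admissible curve, the right side of (5.1) is at most $C\mathcal K$.

For $L\ge0$, set
$$
I_L(t)=\int\big(1+\tanh(\gamma(y-L))\big)E\,dy .
$$
Lemma 5.1 gives, uniformly in $L$,
$$
I_L(t)\le I_L(t_0)+C\int_{t_0}^\infty\mathcal K\qquad(t\ge t_0\ge1). \tag{B.1}
$$
Taking first $t_0$ and then $L$ large shows that $\limsup_{t\to\infty}I_L(t)\to0$ as $L\to\infty$. Moreover, $I_0\le I_L+C_LA$, and $A(t_j)\to0$ along some sequence $t_j\to\infty$. Hence $I_0(t_j)\to0$, and (B.1) gives $I_0(t)\to0$. Since $\mathcal E$ is bounded,
$$
\int v(y)E\,dy\to0\quad\text{for every bounded }v\text{ with }v(-\infty)=0. \tag{B.2}
$$

In particular, $A$, $B$ and $\langle Z_c,W\rangle$ tend to zero. By (5.6), $\mu\to0$. By (6.2), $Q$ converges, so $c(t)$ has a limit $c_\infty$. It satisfies $|c_\infty-c_0|\le C\delta$, and $\dot X\to c_\infty$.

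Finally, fix $v_0\in(V,c_1)$ and $\gamma'\in(0,\frac12)$ with $v_0(1-3\gamma'^2)>V$. These depend only on $c_1$ and $K$, so we may assume that $\delta_1$ was chosen small enough for Lemma 5.1 to apply to them. Use the curve $s(t)=X(t_0)+v_0(t-t_0)$ for $t\ge t_0$. Since $s(t)\le c_1t$ for large $t$,
$$
\limsup_{t\to\infty}\int_{x>c_1t}E\,dx\le C\int\big(1+\tanh(\gamma'y)\big)E(t_0)\,dy+C\int_{t_0}^\infty\mathcal K .
$$
By (B.2), the right side tends to zero as $t_0\to\infty$. Thus $(W,\psi)\to0$ in $L^2(c_1t,\infty)$. Lemma 2.1 and $c(t)\to c_\infty$ show that $(\bar U,\bar\phi)-\mathcal W_{c_\infty,X(t)}\to0$ in the same norm. This proves (1.4) and completes the proof of Theorem 1.2. ∎
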